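\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\WW}{\mathcal W}
\newcommand{\ee}{\mathbf e}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\onevar}{1\textnormal{-var}}

\begin{document}

\title{A Sard theorem for the It\^o map and a converse to Malliavin's criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ solve a possibly degenerate stochastic differential equation whose coefficients are of Gevrey order $s$ in space. For $s<5/2$ we prove that $Y_t$ has a density if and only if its Malliavin matrix is almost surely invertible. More precisely, on the event that this matrix has rank $r$, the law of $Y_t$ has Hausdorff dimension $r$. We also show, by a time-dependent example in the plane, that $5/2$ cannot be replaced by any larger number.
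\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a Brownian motion in $\R^d$ and consider the Stratonovich equation
\begin{equation}\label{eq:SDE}
dY_t=V_0(t,Y_t)\,dt+\sum_{i=1}^d V_i(t,Y_t)\circ dW^i_t\;,\qquad Y_0=y_0\in\R^n\;,
\end{equation}
with smooth coefficients. Write $J_t$ for the Jacobian of its flow at $y_0$ and
\[
\Gamma_t=\sum_{i=1}^d\int_0^t \big(J_u^{-1}V_i(u,Y_u)\big)\big(J_u^{-1}V_i(u,Y_u)\big)^{T}du
\]
for the reduced Malliavin matrix. The basic criterion of Malliavin calculus says that $Y_t$ has a density if $\Gamma_t$ is a.s.\ invertible~\cite{Mal,Bis,BH}. Invertibility follows from H\"ormander's bracket condition~\cite{Hor}, and also from weaker conditions which allow the brackets to degenerate to infinite order~\cite{KS,BM}. See~\cite{Bog} for a broad account.

This paper is about the converse: does the existence of a density force $\Gamma_t$ to be invertible? The paths on which $\Gamma_t$ is singular are the critical points of the It\^o map $W\mapsto Y_t$, so the question asks for a Sard theorem on Wiener space.

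The answer is known to be yes in two rigid situations. For autonomous real analytic coefficients, if the bracket condition fails at $y_0$, then Nagano's theorem~\cite{Nag} confines $Y_t$ to a submanifold of positive codimension (see also~\cite{IK}). For vectors of Wiener polynomials, a singular Malliavin matrix forces an algebraic relation between the components~\cite{Kus,NNP}. In both cases the rank of the matrix is deterministic. Once cut-off functions are allowed as coefficients, the rank is random, and a path can pass infinitely many regions in which the brackets behave differently. We are not aware of an earlier converse for any class of coefficients that contains cut-off functions. Nor can one appeal to a deterministic Sard theorem. That theorem fails in infinite dimensions~\cite{Kup}, and it has recently been shown to fail for end-point maps of smooth bracket-generating systems~\cite{LRT26,WZ}. The positive results of~\cite{LRT24} concern very regular controls.

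Our main result (Theorem~\ref{thm:Sard}) proves the converse for all equations whose coefficients are of Gevrey order $s<5/2$ in space. No assumption is made on the brackets or on the set where they degenerate. We show that, on the event that $\Gamma_t$ has rank $r$, the law of $Y_t$ is carried by a set of dimension $r$. This identifies the absolutely continuous part of the law. It also shows that the existence of a density, the strong Feller property at $y_0$, and the a.s.\ invertibility of $\Gamma_t$ are equivalent (Corollary~\ref{cor:equiv}).

The proof is a counting argument. Almost every path carries a manifold, which we call its leaf, that contains all perturbations of the solution up to errors of infinite order. Gevrey regularity turns this into an error of order $\exp(-\rho^{-1/(s-1)})$ on balls of radius $\rho$. We show that, to this accuracy, the leaf can be described by about $\rho^{-2/3}$ bits, far fewer than the $\rho^{-2}$ bits needed to describe the path to accuracy $\rho$. To do so we rotate the noise on a short time interval into an independent sample while keeping its increment and L\'evy area fixed. The leaf can change appreciably only if the rank jumps for a sizeable set of angles. This is rare, because the rank of one path jumps at most $n$ times. The condition $s<5/2$ is the inequality $2/3<1/(s-1)$.

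Several ingredients are borrowed. Bounding critical values by metric entropy is Yomdin's approach to Sard's theorem~\cite{Yom}, the Gaussian rotation is that of Maurey and Pisier~\cite{Pis}, and the description of the path uses random coding~\cite{CT}. A competition between flatness and the number of obstacles also appears in the work of Christ and Fu~\cite{CF} on planar magnetic Schr\"odinger operators.

Our second result (Theorem~\ref{thm:sharp}) is that the exponent is optimal. For every $s>5/2$ we give a planar equation of Gevrey order $s$ with a smooth density, whose Malliavin matrix is singular with probability close to one. The mechanism is that of Kupka's example~\cite{Kup}, tuned to Brownian scaling. We do not decide the borderline case $s=5/2$. Our example depends on time, and we do not know whether a larger exponent is possible for autonomous equations.

\subsection{Notation}

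We work on the time interval $[0,1]$. The coefficients are smooth, and we call them \emph{of Gevrey order} $s$ if, for some $R$,
\[
|\partial_t^k\partial_y^\alpha V_i(t,y)|\le R^{|\alpha|+1}(\alpha!)^s\qquad\text{for all } k\le3 \text{ and all }\alpha,i,t,y\;.
\]
These classes increase with $s$, so we always take $s>1$. We call a family of maps \emph{uniformly Gevrey} if they are defined on balls of a common radius and satisfy $|\partial^\alpha G|\le R^{|\alpha|}(\alpha!)^s$ for $|\alpha|\ge1$ with a common $R$. This property is preserved by composition, and by local inversion when the inverse Jacobians are bounded~\cite{Kom}. We let $r_t$ be the rank of $\Gamma_t$, which is non-decreasing in $t$, and $(\FF_t)$ the filtration of $W$.

We solve~\eqref{eq:SDE} pathwise, and refer to~\cite{FV} for the following facts on rough paths. Fix $p\in(2,3)$. In Section~\ref{sec:Sard} all times are dyadic rationals, and only the increments of a driving path matter. A continuous path $x$ on $I=[a,b]$ is \emph{liftable} if the step-$2$ lifts of its dyadic piecewise linear interpolations converge in $p$-variation. The limit is its lift, and $\|x\|_I$ denotes the homogeneous $p$-variation norm of the lift. Linear images and concatenations of liftable paths are liftable. So is $(x,h)$ for absolutely continuous $h$, and $\|(x,h)\|_I\le C(\|x\|_I+|h|_{\onevar})$. A Brownian motion $B$ is a.s.\ liftable, and
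\begin{equation}\label{eq:tail}
\PP\big[\|B\|_I>\lambda|I|^{1/2}\big]\le C\exp(-\lambda^2/C)\;.
\end{equation}

We write $\Phi^x_I:\R^n\to\R^n$ for the flow from time $a$ to time $b$ of~\eqref{eq:SDE} driven by $x$, and put $E_t(x)=\Phi^x_{[0,t]}(y_0)$, so that $Y_t=E_t(W)$. Suppose that $\|x\|_I\le C\ell$ and $|I|\le\ell^2\le1$, and let $x^i_I$, $x^{ij}_I$ be the components of the lift over $I$. The Euler estimate and variation of constants give
\begin{align}
\Phi_I^x(y)&=y+V_0|I|+\sum_iV_i\,x_I^i+\sum_{i,j}(V_i\cdot\nabla)V_j\,x^{ij}_I+O(\ell^3)\;,\label{eq:Euler}\\
\partial_u\Phi_I^{x+uh}(y)\big|_{u=0}&=\sum_iV_i\,(h^i_b-h^i_a)+O(\ell\,|h|_{\onevar})\;,\label{eq:variation}
\end{align}
where the fields are evaluated at $(a,y)$.

Finally, $e_1,e_2,\ldots$ is the Schauder basis of the Cameron--Martin space of $W$. Its finite linear combinations are the dyadic piecewise linear paths started at $0$. A \emph{tuple} $\ee$ is a finite list $(e_{k_1},\ldots,e_{k_m})$ of distinct basis elements, and $u\cdot\ee=\sum_ju_je_{k_j}$.

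\section{Sard theorem}\label{sec:Sard}

\subsection{Contact of infinite order}

This subsection is deterministic.

\begin{definition}
Let $G$ be a smooth map from a neighbourhood of $0\in\R^m$ to $\R^n$, and $\Lambda$ a submanifold through $G(0)$. We write $G\sqsubset\Lambda$ if $\dist(G(v),\Lambda)=O(|v|^N)$ for every $N$. Two submanifolds of the same dimension have \emph{infinite contact} at a common point if a parametrisation $P$ of one, centred at that point, and the other manifold $\Lambda$ satisfy $P\sqsubset\Lambda$.
\end{definition}

In a chart which straightens $\Lambda$, the relation $G\sqsubset\Lambda$ says that the normal component of $G$ has zero Taylor series. Infinite contact is thus an equivalence relation, and $G\sqsubset\Lambda$ depends only on the class of $\Lambda$.

\begin{lemma}\label{lem:flat}
Let $G$ and $P$ range over uniformly Gevrey families, with $P$ uniformly bi-Lipschitz and $G(0)=P(0)$. Let $\Lambda$ be the image of $P$. There are $c,C>0$ such that $G\sqsubset\Lambda$ implies
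\[
\dist(G(v),\Lambda)\le C\exp\big(-c|v|^{-1/(s-1)}\big)\qquad\text{for } |v|\le c\;.
\]
\end{lemma}

\begin{proof}
Extend $P$ linearly in the directions normal to $\Lambda$ at $P(0)$ and invert. This gives a uniformly Gevrey chart which straightens $\Lambda$. The normal component $f$ of $G$ in this chart has zero Taylor series, so $|f(v)|\le(C|v|)^k(k!)^{s-1}$ for all $k\ge1$. Now optimise in $k$.
\end{proof}

\begin{lemma}\label{lem:rank}
Suppose that $DG(0)$ has rank $r$ and that all minors of order $r+1$ of $DG$ vanish to infinite order at $0$. Let $H\subset\R^m$ be a subspace of dimension $r$ on which $DG(0)$ is injective, and $\Lambda$ the image under $G$ of a small ball of $H$. Then $G\sqsubset\Lambda$.
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, the hypothesis on the minors is independent of coordinates. Choose coordinates in which $H=\{v''=0\}$ and $G(v',v'')=(v',g(v',v''))$ with $g(v',0)=0$. Up to sign, the entries of $\partial_{v''}g$ are minors of order $r+1$. Hence $g$ has zero Taylor series.
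\end{proof}

The next lemma says that flows inherit the regularity of the coefficients. Its proof uses standard tools and is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:flow}
Fix $m$ and $K$. Let $I\subset[0,1]$, and let $z$ be a liftable path in $\R^m$ with $\|z\|_I\le K$. The maps
\[
(A,y)\mapsto\Phi_I^{Az}(y)\;,\qquad A\in\R^{d\times m}\;,\quad |A|\le K\;,\quad y\in\R^n\;,
\]
are uniformly Gevrey, and are uniformly bi-Lipschitz diffeomorphisms in $y$, with constants independent of $I$ and $z$. Each of their derivatives depends continuously on the lift of $z$.
\end{lemma}

\subsection{Leaves}

The derivatives of $E_t$ at $W$ in the directions $e_k$ span the range of $J_t\Gamma_t$, which has dimension $r_t$.

\begin{definition}
A \emph{leaf} at time $t$ is a submanifold $\Lambda\ni Y_t$ of dimension $r_t$ such that $\big(u\mapsto E_t(W+u\cdot\ee)\big)\sqsubset\Lambda$ for every tuple $\ee$.
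\end{definition}

Whether $\Lambda$ is a leaf at time $t$ depends only on $W|_{[0,t]}$.

\begin{lemma}\label{lem:leaf}
Almost surely the following holds for every $t$. Let $\ee$ be a tuple of length $r_t$ for which $u\mapsto E_t(W+u\cdot\ee)$ is an immersion at $0$. Then the image of a small ball under this map is a leaf, and the leaves are exactly the manifolds in infinite contact with it.
\end{lemma}

\begin{proof}
A smooth function on $\R^m$ vanishes to infinite order at every Lebesgue density point of its zero set. Fix a tuple $\ee'$, and condition on the Schauder coefficients of $W$ outside $\ee'$. The remaining coefficients have a density. So, almost surely, every minor of the Jacobian of $u\mapsto E_t(W+u\cdot\ee')$ which vanishes at $0$ does so to infinite order. This holds simultaneously for all $t$ and $\ee'$. Apply Lemma~\ref{lem:rank} to the tuples $\ee'$ containing $\ee$. The last assertion follows because all leaves have dimension $r_t$.
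\end{proof}

We need to perturb the noise in rough directions as well.

\begin{lemma}\label{lem:transport}
Let $I=[a,b]$, and let $(X,X')$ be a Brownian motion on $I$ in $\R^d\times\R^{d'}$, independent of $\FF_a$. Let $W*X$ be the concatenation of $W|_{[0,a]}$ and $X$. Almost surely, the following holds for every leaf $\Lambda$ of $W$ at time $a$ with parametrisation $P$, $P(0)=Y_a$, every leaf $\Lambda'$ of $W*X$ at time $b$, and every absolutely continuous path $h$ on $I$. With $z=(X,X',h)$,
\begin{equation}\label{eq:transport}
\big((\zeta,A)\mapsto\Phi_I^{X+Az}(P(\zeta))\big)\sqsubset\Lambda'\;.
\end{equation}
If the rank of $W*X$ at time $b$ equals $r_a$, then $\Phi^X_I(\Lambda)$ is a leaf of $W*X$ at time $b$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:leaf} we may assume that $P(\zeta)=E_a(W+\zeta\cdot\ee)$. Replace $z$ by its $k$-th dyadic interpolation $z^k$. The map in~\eqref{eq:transport} is then $E_b$ evaluated at a dyadic piecewise linear perturbation of $W*X$, so the relation holds by the definition of a leaf. The relation says that certain Taylor coefficients vanish. By Lemma~\ref{lem:flow} these depend continuously on the lift of $(X,z^k)$. Since $h^k\to h$ in $1$-variation, it suffices to show that, for $Z=(X,X')$, the lift of $(Z,Z^k)$ converges to that of $(Z,Z)$ a.s.\ along a subsequence.

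Between grid points $u<v$, the difference $\int_u^v(Z-Z^k)\otimes dZ^k$ is a sum over the mesh intervals of the mean of a Brownian bridge times the increment. These terms are independent and centred, so the sum has variance $O(2^{-k}(v-u))$. Inside one mesh interval, the cross integral over $[u,v]$ has $L^2$ norm $O(2^{k/2}(v-u)^{3/2})$. By Chen's relation, the second level of $(Z,Z^k)$ over any $[u,v]$ is $O(v-u)$ in $L^2$, uniformly in $k$, and converges in $L^2$ to that of $(Z,Z)$. All moments are equivalent in the second chaos, so Kolmogorov's criterion for rough paths gives convergence in probability in $p$-variation.

For the last assertion, take $A=0$ in~\eqref{eq:transport} and compare dimensions.
\end{proof}

We now fix, once and for all, one leaf $\Lambda_t$ of $W$ at each time $t$. The rank takes finitely many values. For each value, choose a time at which it is taken and the leaf given there by Lemma~\ref{lem:leaf}. Transport this leaf by the flow of $W$, forwards or backwards, to the other times with the same rank. By Lemmas~\ref{lem:leaf} and~\ref{lem:transport}, the results are leaves. By Lemma~\ref{lem:flow}, they have parametrisations $P_t$, with $P_t(0)=Y_t$, which are uniformly Gevrey and uniformly bi-Lipschitz, with constants depending on $W$. This choice anticipates the future, which is harmless because Lemma~\ref{lem:transport} applies to all leaves at once.

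\subsection{A short description of the leaf}

From now until the end of the section, $s<5/2$. Fix $\beta$ with $2/3<\beta<1/(s-1)$. The parameter $\rho$ runs through the sequence $8^{-k}$, $k\ge1$, and we set
\[
L=\log(1/\rho)\;,\qquad\delta=\exp(-\rho^{-\beta})\;,\qquad\ell_I=L|I|^{1/2}\;.
\]
Constants in $O(\cdot)$ may depend on $W$ and on a tuple $\ee$, but not on $\rho$ or $I$. We write $\tilde O(\rho)$ for $O(L^C\rho)$ with a deterministic $C$.

\begin{proposition}\label{prop:code}
On an extension of the probability space there are finite sets $\WW_\rho$ of liftable paths on $[0,1]$, jointly independent of $W$, with
\[
|\WW_\rho|\le\exp(CL^3\rho^{-2/3})\;,
\]
and with the following properties. Each $x\in\WW_\rho$ comes with a partition of $[0,1]$ into at most $L^2\rho^{-2/3}$ intervals $I$, which satisfy $|I|\le\rho^{2/3}$ and $\|x\|_I\le\ell_I$. Almost surely, for every tuple $\ee$ and all sufficiently small $\rho$, some $x\in\WW_\rho$ satisfies the following on every interval $I=[a,b]$ of its partition:
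\begin{enumerate}
\item the values and the Jacobians of $\Phi_I^x$ and $\Phi^W_I$ at $Y_a$ differ by $O(\rho^4)$;
\item $\dist\big(\Phi_I^{x+u\cdot\ee}(y),\Lambda_b\big)\le\delta$ whenever $y\in\Lambda_a$, $|y-Y_a|\le\rho$ and $|u|\le\rho$.
\end{enumerate}
\end{proposition}

We first construct the candidates for $x$. Let $\mathcal D$ be the set of standard dyadic intervals with $\rho^2\le|I|\le\rho^{2/3}$, so that $|\mathcal D|\le2\rho^{-2}$. For each $\rho$, $I\in\mathcal D$ and $i\le d$, take a sequence of scalar Brownian motions on $I$, called \emph{codewords}, and one further scalar Brownian motion $B'$. All of these are independent of each other and of $W$. A \emph{word} on $I$ is a path in $\R^d$ whose $i$-th coordinate is a codeword from the $i$-th sequence, for every $i$.

\medskip
\emph{Choice of a word.} Fix $I=[a,b]$ and put $X^{(0)}=W|_I$. We replace the coordinates by codewords one at a time. Suppose that $X^{(i-1)}$ is a Brownian motion independent of $\FF_a$, and condition on $\FF_a$ and on its coordinates $x^j$, $j\ne i$. Let $f_1,\ldots,f_d$ be an orthonormal basis, obtained by the Gram--Schmidt procedure, of the space of scalar Cameron--Martin paths on $I$ whose derivative is a linear combination of $1$ and the $x^j-x^j_a$. Note that $|f_k|_{\onevar}\le|I|^{1/2}$.

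For a scalar Brownian motion $B$ independent of the conditioning, let $x[B]$ be the path with $i$-th coordinate $B$ and other coordinates $x^j$, and put
\[
\langle f_k,B\rangle=\int_I\dot f_k\,dB\;,\qquad\Pi B=\sum_k\langle f_k,B\rangle f_k\;.
\]
These integrals are linear combinations of components of the lift of $x[B]$ over $I$. Conversely, those components depend on $B$ only through $\Pi B$. Associate with $B$ the vector
\[
\Big((\langle f_k,B\rangle)_k\;,\ \Phi_I^{x[B]}(Y_a)-Y_a\;,\ D\Phi_I^{x[B]}(Y_a)\Big)\in\R^{d+n+n^2}\;.
\]
Cover $[-L,L]^{d+n+n^2}$ by disjoint cubes of side $\rho^4$, and regard the rest of the space as one more cell. The number $N_0$ of cells is at most $\rho^{-C}$. Define $X^{(i)}$ by replacing the $i$-th coordinate of $X^{(i-1)}$ with the first codeword whose vector lies in the same cell.

Given the cell, the chosen codeword has the law of a Brownian motion conditioned on that cell. Hence $X^{(i)}$ is again a Brownian motion independent of $\FF_a$. If the cells have probabilities $q_c$, the index of the codeword exceeds $M$ with probability $\sum_cq_c(1-q_c)^M\le N_0/M$. We take $M=\lceil N_0\rho^{-3}\rceil$. The last path $X^{(d)}$ is a word.

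\medskip
\emph{Arcs.} Keep the notation of step $i$. Let $X$ be either $X^{(i-1)}$ or $X^{(i)}$, with $i$-th coordinate $B$. For $\theta\in[0,\pi/2]$ put
\begin{align*}
B_\theta&=\Pi B+\cos\theta\,(B-\Pi B)+\sin\theta\,(B'-\Pi B')\;,\\
B'_\theta&=\Pi B'-\sin\theta\,(B-\Pi B)+\cos\theta\,(B'-\Pi B')\;,
\end{align*}
and $X_\theta=x[B_\theta]$. This defines $2d$ arcs for each $I$. By rotational invariance, for each $\theta$ the pair $(X_\theta,B'_\theta)$ is a Brownian motion independent of $\FF_a$. Since $\Pi B_\theta=\Pi B$, the increment and the second level of $X_\theta$ over $I$ do not depend on $\theta$. The two arcs of step $i$ start at $X^{(i-1)}$ and $X^{(i)}$. Their end points differ only in the $i$-th coordinate, by the image under $\Pi$ of the difference between the old and new coordinates.

Call $\theta$ \emph{good} for an arc if the rank of $W*X_\theta$ at time $b$ equals $r_a$, and $(W|_{[0,a]},X_\theta,B'_\theta)$ lies in the event of full probability of Lemma~\ref{lem:transport}. Call $I$ \emph{bad} if, for one of its arcs, either $0$ or $\pi/2$ is not good, or the angles that are not good have Lebesgue measure greater than $\rho|I|^{-1/2}$.

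\begin{lemma}\label{lem:bad}
The expected number of bad intervals in $\mathcal D$ is at most $C\rho^{-2/3}$.
\end{lemma}

\begin{proof}
Each fixed $\theta$ fails to be good with probability $p_I=\PP[r_b>r_a]$. By Fubini's theorem, Markov's inequality and $|I|^{1/2}\ge\rho$,
\[
\PP[I\text{ is bad}]\le C\,p_I\,|I|^{1/2}\rho^{-1}\;.
\]
The rank jumps at most $n$ times, so the sum of $p_I$ over the intervals of a given length is at most $n$. Summing over the dyadic lengths up to $\rho^{2/3}$ gives $C\rho^{1/3}\rho^{-1}$.
\end{proof}

By~\eqref{eq:tail}, Gaussian tails and the choice of $M$, the following statements hold for all $I\in\mathcal D$ and all $i$, outside an event of probability at most $C\rho$:
\begin{itemize}
\item the chosen codewords have index at most $M$;
\item $\|(X,B')\|_I\le\ell_I$ and $|\langle f_k,B\rangle|,|\langle f_k,B'\rangle|\le L$ for every arc;
\item $\|(W,x)\|_I\le\ell_I$ for every word $x$ with indices at most $M$.
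\end{itemize}
By the Borel--Cantelli lemma they hold a.s.\ for all small $\rho$, and we assume them from now on. In particular, by Lemma~\ref{lem:flow}, every cell used in choosing a word is a cube of side $\rho^4$.

\begin{lemma}\label{lem:compatible}
Almost surely, for every tuple $\ee$ and all small $\rho$, the word $X^{(d)}$ satisfies \textnormal{(1)} and \textnormal{(2)} on every $I\in\mathcal D$ which is not bad or has length $\rho^2$.
\end{lemma}

\begin{proof}
By the choice of the cells, (1) holds for each $X^{(i)}$.

For (2) we use one estimate repeatedly. Suppose that the conclusion of Lemma~\ref{lem:transport} holds for $(X,X')$, and that $z=(X,X',h)$ satisfies $\|z\|_I=O(\ell_I)$. Put $\Lambda'=\Lambda_b$ if $X=W|_I$, or $\Lambda'=\Phi_I^X(\Lambda_a)$ if the rank of $W*X$ does not increase on $I$. Apply Lemma~\ref{lem:flow} to $z/\ell_I$, and Lemma~\ref{lem:flat} in the variable $v=(\zeta,\ell_IA)$. Since $\beta<1/(s-1)$, we obtain for small $\rho$
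\begin{equation}\label{eq:step}
\dist\big(\Phi_I^{X+Az}(P_a(\zeta)),\Lambda'\big)\le\delta^2\qquad\text{if}\quad|\zeta|+\ell_I|A|=\tilde O(\rho)\;.
\end{equation}

Suppose first that $|I|=\rho^2$, so that $\ell_I=L\rho$. There are countably many words, each independent of $W$, so Lemma~\ref{lem:transport} holds with $X=W|_I$ and $X'=X^{(d)}$. Take $h=\ee$. Then $X^{(d)}+u\cdot\ee=X+Az$ with $|A|=O(1)$, and~\eqref{eq:step} gives (2).

Suppose now that $I$ is not bad. On each arc choose $O(|I|^{1/2}/\rho)$ good angles, including $0$ and $\pi/2$, with gaps at most $4\rho|I|^{-1/2}$. For $i=1,\ldots,d$ in turn, run forwards along the arc of $X^{(i-1)}$ and then backwards along the arc of $X^{(i)}$. This gives a chain of paths
\[
W|_I=x_0,\ x_1,\ \ldots,\ x_N=X^{(d)}\;,\qquad N=O(1/\rho)\;,
\]
none of which increases the rank. The chain has two properties.

First, $x_{k+1}=x_k+Az$, where $z$ is admissible in~\eqref{eq:step} for $X=x_k$ and $\ell_I|A|=\tilde O(\rho)$. Along an arc, take $z=(X_\theta,B'_\theta,\Pi B,\Pi B')$ and use
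\[
B_{\theta'}=\Pi B+\cos(\theta'-\theta)(B_\theta-\Pi B)+\sin(\theta'-\theta)(B'_\theta-\Pi B')\;.
\]
Where the two arcs of step $i$ meet, the difference is an absolutely continuous path of variation $O(\rho^4)$, and we take a multiple of it as $h$. Where two steps meet, the paths coincide.

Second, $|\Phi_I^{x_k}(Y_a)-Y_b|=\tilde O(\rho)$ for all $k$. This holds at the start of each arc by (1). Along the arc the first two levels of the lift are constant, so by~\eqref{eq:Euler} the value changes by $O(\ell_I^3)$. This is $\tilde O(\rho)$ because $|I|\le\rho^{2/3}$.

Put $S_k=\Phi_I^{x_k}(\Lambda_a)$. By the second property and the bi-Lipschitz bounds, a point of $S_{k+1}$ within $\tilde O(\rho)$ of $Y_b$ has the form $\Phi_I^{x_{k+1}}(P_a(\zeta))$ with $|\zeta|=\tilde O(\rho)$. By the first property and~\eqref{eq:step}, it lies within $\delta^2$ of $S_k$. For $y$ and $u$ as in (2), the point $\Phi_I^{x_N+u\cdot\ee}(y)$ lies within $\tilde O(\rho)$ of $Y_b$, and within $\delta^2$ of $S_N$ by~\eqref{eq:step} with $h=\ee$. Move it successively to $S_N,S_{N-1},\ldots,S_0$. The total displacement is at most $(N+1)\delta^2\le\delta$, so the same bound on the distance to $Y_b$ is available at every step. Finally $S_0=\Lambda_b$, because $r_a=r_b$.
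\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:code}]
Let $\WW_\rho$ consist of all concatenations of words $x$, with indices at most $M$ and $\|x\|_I\le\ell_I$, along partitions of $[0,1]$ into at most $L^2\rho^{-2/3}$ intervals of $\mathcal D$. It depends only on the codewords, and
\[
|\WW_\rho|\le(1+|\mathcal D|M^d)^{L^2\rho^{-2/3}}\le\exp(CL^3\rho^{-2/3})\;.
\]
Start from the partition into intervals of length $\rho^{2/3}$, and keep bisecting bad intervals of length greater than $\rho^2$ until none is left. Each bisection adds one interval. By Lemma~\ref{lem:bad}, the final partition has more than $L^2\rho^{-2/3}$ intervals with probability at most $CL^{-2}$, which is summable along $\rho=8^{-k}$. So a.s., for small $\rho$, the concatenation of the chosen words along this partition lies in $\WW_\rho$. It satisfies (1) and (2) by Lemma~\ref{lem:compatible}.
\end{proof}

\subsection{Sard theorem for the It\^o map}

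It remains to pass from single intervals to the end point.

\begin{lemma}\label{lem:glue}
Almost surely there is a tuple $\ee$ of length $r_1$ such that, as $\rho\to0$,
\[
\min_{x\in\WW_\rho}\ \min_{|u|\le1}|E_1(x+u\cdot\ee)-Y_1|\le\delta^{1-o(1)}\;.
\]
\end{lemma}

\begin{proof}
Choose $\ee$ of length $r_1$ such that the linear map
\[
Tu=\sum_i\int_0^1J_t^{-1}V_i(t,Y_t)\,d(u\cdot\ee)^i_t
\]
is injective. The range of $J_1T$ is then the tangent space of $\Lambda_1$ at $Y_1$. Let $x$ be given by Proposition~\ref{prop:code}, with intervals $I_k=[t_{k-1},t_k]$, $1\le k\le N$. For small $\rho$ we have $N\le L^2\rho^{-2/3}\le1/\rho$. Put $\Psi_t=\Phi^W_{[0,t]}$ and
\[
\Theta_k(u,v)=\Psi_{t_k}^{-1}\circ\Phi_{I_k}^{x+u\cdot\ee}\circ\Psi_{t_{k-1}}(y_0+v)-y_0\;.
\]
These maps have second derivatives of order $O(1)$. By (1), $\Theta_k(0,0)=O(\rho^4)$ and $D_v\Theta_k(0,0)=\mathrm{Id}+O(\rho^4)$. By~\eqref{eq:variation}, the maps $T_k=D_u\Theta_k(0,0)$ are $O(|I_k|)$, and their sum differs by $o(1)$ from a Riemann sum for $T$. For $|u|,|v|=O(\rho^2)$, Taylor's formula gives
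\[
\Theta_k(u,v)=v+T_ku+O(\rho^4)\;.
\]
Let $|u|\le\rho^2$, $v_0=0$ and $v_k=\Theta_k(u,v_{k-1})$, so that $E_{t_k}(x+u\cdot\ee)=\Psi_{t_k}(y_0+v_k)$. Since $N\rho^4\le\rho^3$, induction yields
\begin{equation}\label{eq:linear}
v_k=O(\rho^2)\;,\qquad v_N=Tu+o(\rho^2)\;,
\end{equation}
uniformly in $k$ and $u$.

Let $d_k$ be the distance from $E_{t_k}(x+u\cdot\ee)$ to $\Lambda_{t_k}$. By~\eqref{eq:linear}, a nearest point on the leaf lies within $\rho$ of $Y_{t_k}$. So (2) and Lemma~\ref{lem:flow} give $d_k\le O(1)\,d_{k-1}+\delta$, with $d_0=0$. Therefore
\[
d_N\le\exp(O(L^2\rho^{-2/3}))\,\delta=\delta^{1-o(1)}\;.
\]

By~\eqref{eq:linear} and Brouwer's fixed point theorem, we can choose $|u|\le\rho^2$ such that $v_N$ is orthogonal to the range of $T$. Near $0$, the manifold $\Psi_1^{-1}(\Lambda_1)-y_0$ is a smooth graph over this range, and it passes through $0$. The point $v_N$ lies within $O(d_N)$ of it, and hence $|v_N|=O(d_N)$.
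\end{proof}

\begin{theorem}\label{thm:Sard}
Suppose that the coefficients of~\eqref{eq:SDE} are of Gevrey order $s<5/2$. For $r\in\{0,\ldots,n\}$ define
\[
\mu_r(A)=\PP[\,Y_1\in A,\ \operatorname{rank}\Gamma_1=r\,]\;.
\]
Then $\mu_r$ is carried by a Borel set of Hausdorff dimension at most $r$, and it vanishes on Borel sets of zero $r$-dimensional Hausdorff measure. In particular, $\mu_n$ is the absolutely continuous part of the law of $Y_1$, and $\mu_0+\cdots+\mu_{n-1}$ is its singular part.
\end{theorem}

\begin{proof}
By Fubini's theorem, fix a realisation of the sets $\WW_\rho$ for which Lemma~\ref{lem:glue} holds for almost every $W$. For a tuple $\ee$ of length $r$ and $\eta\in(0,1)$, let $Z_\rho(\ee,\eta)$ be the closed $\delta^{1-\eta}$-neighbourhood of
\[
\{E_1(x+u\cdot\ee):x\in\WW_\rho,\ |u|\le1\}\;.
\]
Apply Lemma~\ref{lem:flow} on each interval of the partition of $x$. It shows that $u\mapsto E_1(x+u\cdot\ee)$ has Lipschitz constant at most $\exp(CL^2\rho^{-2/3})=\delta^{-o(1)}$, with $C$ depending on $\ee$. Also $|\WW_\rho|=\delta^{-o(1)}$, since $\beta>2/3$. So $Z_\rho(\ee,\eta)$ is covered by $\delta^{-r-o(1)}$ balls of radius $2\delta^{1-\eta}$, and $\liminf_{\rho\to0}Z_\rho(\ee,\eta)$ has dimension at most $r/(1-\eta)$. The Borel set
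\[
\bigcap_{\eta\in(0,1)\cap\mathbb Q}\ \bigcup_{\ee}\ \liminf_{\rho\to0}Z_\rho(\ee,\eta)
\]
thus has dimension at most $r$. It carries $\mu_r$ by Lemma~\ref{lem:glue}.

The second assertion is the classical direction. For $r\ge1$, the event $\{r_1=r\}$ is covered by countably many events on which a fixed set of $r$ coordinates of $u\mapsto E_1(W+u\cdot\ee)$ has non-zero Jacobian at $0$, for a fixed tuple $\ee$ of length $r$. Condition on the Schauder coefficients outside $\ee$ and change variables. On each such event, these $r$ coordinates of $Y_1$ have an absolutely continuous law. A set of zero $r$-dimensional measure projects to a Lebesgue null set of $\R^r$.
\end{proof}

Write $Y^y$ for the solution started at $y$.

\begin{corollary}\label{cor:equiv}
Under the hypothesis of Theorem~\ref{thm:Sard}, the following are equivalent:
\begin{enumerate}
\item[(a)] $Y_1$ has a density;
\item[(b)] $\Gamma_1$ is a.s.\ invertible;
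\item[(c)] the law of $Y^y_1$ is continuous in total variation at $y=y_0$;
\item[(d)] $y\mapsto\EE f(Y_1^y)$ is continuous at $y_0$ for every bounded Borel function $f$.
\end{enumerate}
\end{corollary}

\begin{proof}
The theorem gives (a)$\Rightarrow$(b). The other implications are standard.

Assume (b). Split the probability space according to the first tuple of length $n$ which gives a non-zero Jacobian at $y_0$, and condition on the remaining Schauder coefficients. We obtain an absolutely continuous measure $\nu$ on $\R^n$ and smooth maps $G_y\to G_{y_0}$ in $C^1_{\mathrm{loc}}$, with $\det DG_{y_0}\ne0$ $\nu$-a.e. Approximate the density of $\nu$ in $L^1$ by a finite sum of continuous functions supported in small balls on which $G_{y_0}$ is a diffeomorphism. The change of variables formula then shows that the images of $\nu$ converge in total variation. Dominated convergence gives (c), which implies (d).

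Finally, let $A$ be a Lebesgue null set. The flow is a diffeomorphism, so $\PP[Y_1^y\in A]=0$ for a.e.\ $y$. Under (d) this also holds at $y_0$.
\end{proof}

\begin{remark}
Any terminal time can be treated by rescaling. The global bounds on the coefficients can be replaced by local ones if the solution does not explode. Indeed, for $s>1$ there are cut-off functions of Gevrey order $s$, and cutting off the coefficients changes neither $Y_1$ nor $\Gamma_1$ on the event that $Y$ stays in a large ball.
\end{remark}

\section{Sharpness of the exponent}

\subsection{The example}

We consider the planar equation
\begin{equation}\label{eq:example}
dX_t=dW_t\;,\qquad dZ_t=F(t,X_t)\,dt\;.
\end{equation}

\begin{theorem}\label{thm:sharp}
For every $s>5/2$ and $\varepsilon>0$ there is a smooth function $F$ of Gevrey order $s$ such that, for every starting point and every $t\in(0,1]$, the pair $(X_t,Z_t)$ has a $C^\infty$ density, while $\PP[\det\Gamma_t=0]\ge1-\varepsilon$.
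\end{theorem}

The function $F$ reads one bit of $X$ in each of many short time windows and adds a small multiple of it to $Z$. The derivative of $Z$ with respect to the noise vanishes unless one of the readings is ambiguous.

Choose $\sigma\in(1,s)$ and $\gamma<1$ with $3/(2(s-\sigma))<\gamma$. This is possible precisely because $s>5/2$. For a small $\varepsilon'>0$ and $j\ge1$, put
\[
N_j=8^j\;,\qquad\eta_j=\varepsilon'j^{-2}N_j^{-1}\;,\qquad\rho_j=\eta_jN_j^{-1/2}\;,\qquad c_j=\exp(-N_j^\gamma)\;.
\]
Let $\psi_j:\R\to[0,1]$ be $2$-periodic, equal to $0$ on $[\eta_j,1-\eta_j]$ and to $1$ on $[1+\eta_j,2-\eta_j]$, with $|\psi_j^{(m)}|\le(C/\eta_j)^m(m!)^\sigma$.

For $1\le k<N_j$, the \emph{cell} $(j,k)$ is the interval $[k/N_j,(k+1)/N_j]$. Its \emph{window} is the interval of length $\rho_j^2$ which starts at its midpoint. Let $\chi_{j,k}\ge0$ be a smooth function supported in this window, with integral $1$ and $|\chi_{j,k}^{(l)}|\le C_l\rho_j^{-2l-2}$. With numbers $U_{j,k}\in[1,2]$ to be chosen, set
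\[
F(t,x)=\sum_{j\ge1}c_j\sum_{k=1}^{N_j-1}U_{j,k}\,\chi_{j,k}(t)\,\psi_j(N_j^{1/2}x)\;.
\]

\begin{lemma}\label{lem:exdeg}
The function $F$ is smooth and of Gevrey order $s$. If $\varepsilon'$ is small enough, then $\PP[\det\Gamma_1=0]\ge1-\varepsilon$ for every starting point.
\end{lemma}

\begin{proof}
From $w^m\le m!\exp(w)$ with $w=\rho_j^{-1/(s-\sigma)}$, we get
\[
|\partial_t^l\partial_x^mF|\le C_lC^m(m!)^s\sum_jc_j\,\rho_j^{-2l-2}\exp\big((s-\sigma)\rho_j^{-1/(s-\sigma)}\big)\;.
\]
The series converges because $\rho_j^{-1/(s-\sigma)}=o(N_j^\gamma)$.

At the start of a window of level $j$, the variable $N_j^{1/2}X$ is Gaussian with variance at least $1$, so its distance to $\Z$ has a bounded density. Its oscillation over the window is independent of this and has mean at most $C\eta_j$. So it comes within $\eta_j$ of $\Z$ during the window with probability at most $C\eta_j$. The sum over all windows is at most $C\varepsilon'$. If this happens in no window, then $\partial_xF(t,X_t)=0$ for all $t$. In that case $J_t=\mathrm{Id}$ and $\Gamma_t$ has rank one for all $t\in(0,1]$.
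\end{proof}

\subsection{Smoothness of the density}

\begin{lemma}\label{lem:amplitudes}
There are $\tau>0$ and numbers $U_{j,k}\in[1,2]$ with the following property. For all large $j$, all $\omega\in[1,1/c_{j+1}]$ and all $q\in[N_j/j,N_j)$, at most $q/10$ of the indices $k\le q$ satisfy $\dist(\omega U_{j,k},2\pi\Z)<\tau$.
\end{lemma}

\begin{proof}
Take the $U_{j,k}$ independent and uniform. For small $\tau$ and all $\omega\ge1$, we have $\PP[\dist(\omega U_{j,k},2\pi\Z)<2\tau]\le1/20$. By Hoeffding's inequality, for fixed $\omega$ and $q$, the property with $2\tau$ in place of $\tau$ fails with probability at most $\exp(-cN_j/j)$. Take a union bound over the integers $q$ and over a $\tau/2$-net of values of $\omega$, which has at most $\exp(CN_j^\gamma)$ points. Since $\gamma<1$, the Borel--Cantelli lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Fix these $U_{j,k}$ and $t\in(0,1]$. In view of Lemma~\ref{lem:exdeg}, it suffices to show that $\varphi(\xi,\lambda)=\EE\exp(i\xi X_t+i\lambda Z_t)$ decays faster than any polynomial. Write $W$ on $[0,t]$ as a linear function plus an independent bridge, and integrate by parts $m$ times in $W_t$. This gives
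\begin{equation}\label{eq:xi}
|\varphi(\xi,\lambda)|\le C_{m,t}(1+|\lambda|)^m|\xi|^{-m}\;.
\end{equation}

For the decay in $\lambda$, fix a small $\kappa\in(0,1)$ and let $|\lambda|$ be large. Let $j$ be the largest index with $\omega:=|\lambda|c_j\ge\kappa$. Call a cell of level $j$ \emph{free} if it lies in $[0,t]$ and meets no window of a level $i<j$. At most $tN_i$ windows of level $i$ meet $[0,t]$, and each meets at most $2+\rho_i^2N_j$ cells of level $j$. For small $\varepsilon'$ this excludes at most $tN_j/3$ cells. So for large $j$ at least $tN_j/2$ cells are free.

Condition on $X$ outside the interiors of the free cells. This determines $X_t$, and the paths in the free cells become independent Brownian bridges. Outside an event of probability at most $2N_j\exp(-N_j/2)$, all these bridges have increments at most $1$. The free cell $(j,k)$ contributes to $Z_t$ the amount
\[
c_jU_{j,k}S_k+R_k\;,\qquad S_k=\int\chi_{j,k}(u)\,\psi_j(N_j^{1/2}X_u)\,du\;,\qquad|R_k|\le Cc_{j+1}\;,
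\]
where $R_k$ comes from the finer levels. Conditionally, $N_j^{1/2}X$ is Gaussian with variance $1/4$ at the midpoint of the cell, and its oscillation over the window tends to $0$ in probability, uniformly, as $j\to\infty$. So $S_k$ takes each of the values $0$ and $1$ with probability bounded below. Let $\varphi_k$ be the conditional characteristic function of the contribution at $\lambda$. Comparing two independent copies of the contribution gives
\[
|\varphi_k|\le1-c\,\big(\dist(\omega U_{j,k},2\pi\Z)-C|\lambda|c_{j+1}\big)_+^2\;.
\]

If $\omega\le1$, the distance is at least $\omega\ge\kappa$, while $|\lambda|c_{j+1}=o(\omega)$. If $\omega>1$, we have $|\lambda|c_{j+1}<\kappa$, and we choose $\kappa$ so that $C\kappa\le\tau/2$. By Lemma~\ref{lem:amplitudes}, the distance is then at least $\tau$ for all but $tN_j/10$ of the free cells. In both cases, at least $tN_j/3$ of the factors $|\varphi_k|$ are bounded by a constant smaller than $1$. Since $\log|\lambda|\le N_{j+1}^\gamma\le8N_j^\gamma$, we conclude that
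\[
|\varphi(\xi,\lambda)|\le C\exp(-ctN_j)\le C\exp\big(-c't(\log|\lambda|)^{1/\gamma}\big)\;.
\]
As $\gamma<1$, this decays faster than any power of $|\lambda|$. Use this bound when $|\xi|\le\lambda^2$, and~\eqref{eq:xi} otherwise.
\end{proof}

\begin{remark}
The exponents in the two halves of the paper match for a reason. With $N$ windows, one bit is read from $X$ at resolution $N^{-1/2}$. If the ambiguous zone has width $\rho$, each reading is ambiguous with probability about $\rho N^{1/2}$. One can therefore afford $N\approx\rho^{-2/3}$ readings. Proposition~\ref{prop:code} shows that, up to logarithms, no equation can do better.
\end{remark}

\appendix

\section{Proof of Lemma~\ref{lem:flow}}\label{app}

We treat time as an additional driver and state variable, and use the following fact~\cite[Ch.~10]{FV}. For drivers of bounded $p$-variation norm and vector fields bounded in $\mathrm{Lip}^3$, the solution is a uniformly Lipschitz function of the initial point, of the vector fields, and of the lift of the driver. Applied to the equation and its time reversal, this gives the bi-Lipschitz bounds. Continuity of the derivatives in the lift will follow by interpolation from the Gevrey bounds, which we prove by analytic approximation.

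Let $\chi$ be a real Schwartz function on $\R^n$ whose Fourier transform equals $1$ on the unit ball and is supported in the ball of radius $2$. For $N=1,2,4,\ldots$, let $V^N$ be the convolution in $y$ of $V=(V_0,\ldots,V_d)$ with $N^n\chi(N\cdot)$. The block $D_N=V^{2N}-V^N$ has spectrum in $\{N\le|\xi|\le4N\}$. Iterating Bernstein's inequality gives
\[
\|D_N\|_{C^3}\le C(Ck^s/N)^{2k}\quad\text{for all }k\ge1\;,\qquad\text{and so}\qquad\|D_N\|_{C^3}\le C\exp(-cN^{1/s})\;.
\]
Moreover $D_N$ extends to an entire function of $y$, and these bounds grow by at most the factor $\exp(4N|\operatorname{Im}y|)$. Put $w_N=c'N^{1/s-1}$, with $c'$ small. On the strip $|\operatorname{Im}y|\le w_{2N}$, the fields $V^N$ and $V^{2N}$ are then bounded in $C^3$ uniformly in $N$, and they differ by at most $C\exp(-cN^{1/s}/2)$ in $C^3$. The strip is convex, so Whitney's linear extension operator~\cite[Ch.~VI]{Ste} extends both fields to $\mathbb C^n=\R^{2n}$ with the same bounds in $\mathrm{Lip}^3$, up to a constant independent of $N$.

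Let $\Phi^N(A,y)$ be the flow for $V^N$, now with complex $A$ and $y$. Compare it with the real solution for $(\operatorname{Re}A,\operatorname{Re}y)$. By the Lipschitz estimate, the solutions for $V^N$ and $V^{2N}$ stay in the strip when $|\operatorname{Re}A|\le K+1$ and $|\operatorname{Im}A|+|\operatorname{Im}y|\le c''w_{2N}$. On this set $\Phi^N$ and $\Phi^{2N}$ are holomorphic, being uniform limits of solutions of holomorphic ordinary differential equations, and they differ by at most $C\exp(-cN^{1/s}/2)$. For real $(A,y)$ and $|\alpha|=k$, Cauchy's estimate gives
\[
|\partial^\alpha(\Phi^{2N}-\Phi^N)|\le C^{k+1}\,k!\,N^{k(1-1/s)}\exp(-cN^{1/s}/2)\;.
\]
The sum of the right-hand side over dyadic $N$ is at most $C^{k+1}(k!)^s$. The map $\Phi^1(A,y)-y$ is bounded and holomorphic on a fixed strip, and $\Phi^N(A,y)\to\Phi_I^{Az}(y)$ for real $(A,y)$. This proves the lemma. \qed

\end{document}
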